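\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\title{The complete set of ground states of the\\ two-dimensional Heisenberg ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fully aligned state of the quantum Heisenberg ferromagnet minimizes the energy of every bond. An infinite system could have further ground states, in which a defect is held in place by conditions at infinity. Koma and Nachtergaele excluded this for the chain. We exclude it on $\Z^2$, for every spin: all ground states are mixtures of aligned product states. The couplings need not be translation invariant. On $\Z^d$ with $d\geq3$, we show that every ground state has energy at most $CR^{d-2}$ in a cube of radius $R$, and that it is aligned if it is periodic in $d-2$ directions. Hence no boundary condition stabilizes a periodic domain wall or vortex line. The proof adapts the stitching argument of Bachmann, De Roeck, Donvil and Fraas to a gapless system with a continuum of ground states. The state to be stitched in is chosen on the basis of a measurement.
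\end{abstract}

\section{Informal statement of the result}

We begin with a loose version of the result and postpone the definitions to Section \ref{sec:setup}. Place a spin $S$ on each site of a large subset of $\Z^2$, and consider a Hamiltonian $H+J$ with the following properties.
\begin{enumerate}
\item $H=\sum_{x,y}\lambda_{xy}(S^2-\mathbf S_x\cdot\mathbf S_y)$, where the couplings $\lambda_{xy}\geq0$ are bounded and of finite range. On nearest neighbour pairs they are bounded away from zero.
\item $J$ acts on the spins at distance larger than $L$ from the origin. Nothing else is required of it, so it may encode any boundary condition.
\end{enumerate}

\noindent\textbf{Informal claim on alignment:} \emph{In any ground state $\Phi$ of $H+J$, neighbouring spins $x,y$ near the origin satisfy
$$
S^2-\langle\Phi,\mathbf S_x\cdot\mathbf S_y\,\Phi\rangle\leq\frac{C}{\log L},
$$
with $C$ independent of $J$. On the infinite lattice $\Z^2$, every ground state of $H$ is a mixture of states in which all spins point the same way.}

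\medskip
The total energy need not be small. If $J$ forces the spins up on the left side of a square and down on the right side, then each row carries an energy of order at least $1/L$. The square thus carries an energy of order at least one. This is also the energy of a skyrmion, the texture that wraps the plane once around the sphere \cite{BP}. A comparison of orders of magnitude therefore cannot decide whether a suitable $J$ traps such an object at the origin. The claim is that no $J$ does.

\subsection{Discussion}

\subsubsection{Earlier classifications}
The ground states of an infinite system are the states whose energy cannot be lowered locally \cite{BR}. They include all limits of finite-volume ground states, and they have been listed completely for few models.

For the ferromagnetic XXZ chain with easy-axis anisotropy, there are kink states besides the two aligned states \cite{ASW,GW}. Matsui \cite{Matsui} proved that this list is complete for $S=1/2$. Koma and Nachtergaele \cite{KN} did so for all $S$, and they also showed that the isotropic chain has only translation invariant ground states. Theirs is the closest earlier result. In higher dimensions the anisotropic model has interface ground states \cite{BCNS}. For the isotropic model, the question of ground states without translation invariance has to our knowledge been open in every dimension $d\geq2$. Theorem \ref{thm:plane} answers it for $d=2$. The two-dimensional classification of \cite{CNN} concerns abelian quantum double models, which are gapped and have commuting terms.

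\subsubsection{Origin of the method}
The strategy is that of Bachmann, De Roeck, Donvil and Fraas \cite{BDDF}. They overwrite a ground state inside a region by a reference state, and bound the cost of the resulting stitch by the energy already present near it. The variational principle then yields an isoperimetric inequality for the energy, which they iterate. This shows that certain frustration-free states are insensitive to large, distant perturbations. See \cite{HTW,CMS} for related results.

The argument of \cite{BDDF} needs the local ground states to be indistinguishable in the bulk. In a ferromagnet they are not, and a fixed reference state will in general produce a stitch whose cost is proportional to its length. We therefore measure the spins to be overwritten, infer the direction of the magnetization along the boundary, and insert a texture that matches it. The outcomes are noisy, and the main work is to balance this noise against the error made by averaging them.

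We borrow three further tools. The measurement uses the coherent state identities of Lieb \cite{Lieb}. Lemma \ref{lem:chain} is a form of an inequality of Correggi, Giuliani and Seiringer \cite{CGS}. The projection onto the sphere from a random centre is due to Hardt, Kinderlehrer and Lin \cite{HKL}, who used it to bound the energy of classical minimizers. Lemma \ref{lem:cube} is a quantum counterpart of their estimate.

\subsubsection{Role of the dimension, and what is not proved}
We do not classify all ground states for $d\geq3$, and we do not expect all of them to be aligned. On $\R^3$ the point defect $x\mapsto x/|x|$ minimizes the classical energy \cite{BCL}. Its energy in a ball of radius $R$ is proportional to $R$, which is the growth allowed by Theorem \ref{thm:space}. Whether it has a quantum analogue remains open. What we exclude is energy concentrated along a lattice subspace of codimension one or two. The rate $1/\log L$ is probably not optimal.

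\section{Setup}\label{sec:setup}

\subsection{Preliminaries}

\subsubsection{Spatial structure}
We work on $\Z^d$ with $d\geq2$, and $|x|$ is the supremum norm. We write $B_r(x)=\{y:|y-x|\leq r\}$, $B_r=B_r(0)$ and $(Z)_r=\bigcup_{x\in Z}B_r(x)$. An \emph{edge} is a pair $xy$ of sites at Euclidean distance one. Splitting $x=(x^\perp,x^\parallel)\in\Z^2\times\Z^{d-2}$, we define the tubes
$$
T(r,\ell)=\{x:|x^\perp|\leq r,\ |x^\parallel|\leq\ell\}.
$$
For $d=2$ we have $T(r,\ell)=B_r$.

\subsubsection{Spins and coherent states}
Fix $S\in\{\frac12,1,\frac32,\dots\}$. Each site carries the space $\mathbb C^{2S+1}$ and the normalized spin $s_x=\mathbf S_x/S$. For a unit vector $n\in\Sph$, let $\ket n$ be the normalized eigenvector of $n\cdot s$ with eigenvalue $1$. Put $P_n=(2S+1)\ket n\bra n$ and $\xi(n)=\frac{S+1}{S}n$. With $dn$ the uniform probability measure on $\Sph$, we have \cite{Lieb}
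\begin{equation}\label{eq:coherent}
\bra n s\ket n=n,\qquad\int P_n\,dn=1,\qquad\int\xi(n)P_n\,dn=s .
\end{equation}
Note that $|\xi(n)|\leq3$. The product state with $\ket u$ on every site is denoted by $\omega_u$. We call a state \emph{aligned} if it equals $\int\omega_u\,\mu(du)$ for some probability measure $\mu$ on $\Sph$.

\subsubsection{Misalignment}
Let $D_{xy}=1-s_x\cdot s_y$ for $x\neq y$, and $D_{xx}=0$. Then $0\leq D_{xy}\leq4$. Given a state $\omega$ and a finite set $Z$, we write
$$
g(x,y)=\omega(D_{xy}),\qquad E(Z)=\sum_{\text{edges }xy\subset Z}g(x,y).
$$
The following standard facts are proved in Appendix \ref{app:qubits}.

\begin{lemma}\label{lem:chain}
For any sites $x_0,\dots,x_k$, we have $D_{x_0x_k}\leq4k\sum_{i=1}^kD_{x_{i-1}x_i}$.
\end{lemma}

\begin{lemma}\label{lem:aligned}
A state is aligned if and only if $g$ vanishes on all edges.
\end{lemma}

\subsection{Hamiltonian and ground states}
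The Hamiltonian is a formal sum $H=\sum_xh_x$ of self-adjoint terms. We say that $\omega$ is a \emph{ground state in $\Lambda\subset\Z^d$} if
\begin{equation}\label{eq:gs}
\omega(A^*[H,A])\geq0\qquad\text{for all local $A$ supported in }\Lambda .
\end{equation}
For $\Lambda=\Z^d$ this is the usual definition of a ground state \cite{BR}. Suppose that a finite system contains all terms $h_x$ that act on $B_L$, and an arbitrary further term $J$ supported outside $B_L$. Any of its ground states, extended to $\Z^d$ in any way, is then a ground state in $B_L$.

\subsection{Assumptions}
We need a single assumption.

\begin{assumption}[Ferromagnetism]\label{ass}
There are an integer $\rho\geq1$ and numbers $c_h,C_h>0$ such that each $h_x$ is supported in $B_\rho(x)$ and
$$
c_h\sum_{y:\,xy\text{ an edge}}D_{xy}\ \leq\ h_x\ \leq\ C_h\sum_{\text{edges }yz\subset B_\rho(x)}D_{yz}.
$$
\end{assumption}

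This holds for the nearest neighbour Heisenberg ferromagnet. By Lemma \ref{lem:chain}, it also holds for the Hamiltonians of Section 1. It does not require invariance under translations or spin rotations. Every aligned state has $\omega(h_x)=0$ for all $x$, and is therefore a ground state.

\subsection{Result}
Constants $C,c$ depend only on $d,S,\rho,c_h,C_h$.

\begin{theorem}\label{thm:plane}
Let $d=2$. If $\omega$ is a ground state in $B_L$ with $L\geq2$, then
$$
E(B_r)\leq\frac{C}{\log L}\qquad\text{for all }r\leq L^{1/6}.
$$
The ground states of $H$ on $\Z^2$ are exactly the aligned states.
\end{theorem}

\begin{theorem}\label{thm:space}
Let $d\geq3$ and let $\omega$ be a ground state of $H$ on $\Z^d$.
\begin{enumerate}
\item $E(B_R(x))\leq CR^{d-2}$ for all $x$ and all $R\geq1$.
\item $\lim_{\ell\to\infty}\ell^{2-d}E(T(R,\ell))=0$ for every $R$.
\item If $\omega$ is invariant under a group of translations of rank $d-2$, then it is aligned.
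\end{enumerate}
\end{theorem}

In particular, a ground state on $\Z^3$ that is invariant under a single non-zero translation is aligned.

\section{Proof of Theorems \ref{thm:plane} and \ref{thm:space}}

Constants may change from line to line unless they carry an index. All radii are integers.

\subsection{Stitching maps}

Fix a state $\omega$ and a finite region $Z$. We measure every spin of $Z$ with the resolution of the identity in \eqref{eq:coherent}. The outcome $\mathbf n=(n_x)_{x\in Z}$ has the law $\omega(P_{\mathbf n})\,d\mathbf n$, where $P_{\mathbf n}=\bigotimes_{x\in Z}P_{n_x}$. We write $\E$ for the expectation and $\xi_x=\xi(n_x)$.

A spin $y\notin Z$ is left with a conditional magnetization $m_y(\mathbf n)\in\R^3$, defined by $\omega(P_{\mathbf n}s_y)=\omega(P_{\mathbf n})\,m_y(\mathbf n)$. It satisfies $|m_y|\leq1$. By \eqref{eq:coherent}, for $z,z'\in Z$ and $y\notin Z$,
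\begin{equation}\label{eq:twopoint}
\E[\xi_z\cdot\xi_{z'}]=1-g(z,z')+\kappa\,\delta_{zz'},\qquad \E[\xi_z\cdot m_y]=1-g(z,y).
\end{equation}
Here $\kappa=|\xi|^2-1\leq8$ accounts for the measurement noise.

We will build a texture by taking linear combinations of the $\xi_z$, and these must be turned into unit vectors. For $a\in\R^3$ with $|a|\leq1/2$ and $v\neq a$, let $\pi_a(v)$ be the point where the ray from $a$ through $v$ meets $\Sph$. Let $\E_a$ denote the uniform average over $|a|\leq1/2$, and put
$$
Q(v,m)=1-2\,v\cdot m+|v|^2 .
$$

\begin{lemma}\label{lem:projection}
For all $v,v',m\in\R^3$ with $|m|\leq1$,
$$
\E_a|\pi_a(v)-\pi_a(v')|^2\leq C|v-v'|^2,\qquad\E_a[1-\pi_a(v)\cdot m]\leq C\,Q(v,m).
$$
\end{lemma}
The proof is in Appendix \ref{app:projection}.

\begin{definition}
A \emph{texture} on $Z$ is a family $v=(v_x)_{x\in Z}$ of measurable functions of $\mathbf n$, with values in $\R^3$ and $|v_x|\leq3$. Its \emph{stitching map} sends $\omega$ to the state
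$$
\omega'(O)=\E_a\int\omega(K_{\mathbf n,a}^*OK_{\mathbf n,a})\,d\mathbf n,\qquad K_{\mathbf n,a}=(2S+1)^{|Z|/2}\bigotimes_{x\in Z}\ket{\pi_a(v_x(\mathbf n))}\bra{n_x}.
$$
\end{definition}
In words, the spins of $Z$ are measured and then prepared anew in the directions $\pi_a(v_x)$. The same $a$ is used at all sites.

\begin{proposition}\label{prop:stitch}
If $\omega$ is a ground state in $Z$, then for any texture $v$ on $Z$,
\begin{equation}\label{eq:stitch}
E(Z)\leq C\sum_{xy\subset Z}\E|v_x-v_y|^2+C\sum_{xy:\,x\in Z,\,y\notin Z}\E\,Q(v_x,m_y)+C\,E\big((Z)_{2\rho}\setminus Z\big),
\end{equation}
where both sums run over edges.
\end{proposition}

\begin{proof}
Apply \eqref{eq:gs} to $A=K_{\mathbf n,a}$ and integrate. Since $\int K_{\mathbf n,a}^*K_{\mathbf n,a}\,d\mathbf n=1$, we obtain $\sum_{x\in(Z)_\rho}(\omega'(h_x)-\omega(h_x))\geq0$. Assumption \ref{ass} then gives
$$
c_hE(Z)\leq\sum_{x\in(Z)_\rho}\omega(h_x)\leq\sum_{x\in(Z)_\rho}\omega'(h_x)\leq C\sum_{\text{edges }xy\subset(Z)_{2\rho}}\omega'(D_{xy}).
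$$
Write $u_x=\pi_a(v_x)$. There are three kinds of edges:
$$
\omega'(D_{xy})=\begin{cases}\frac12\,\E\,\E_a|u_x-u_y|^2&x,y\in Z,\\[1mm] \E\,\E_a[1-u_x\cdot m_y]&x\in Z,\ y\notin Z,\\[1mm] g(x,y)&x,y\notin Z.\end{cases}
$$
The claim follows from Lemma \ref{lem:projection}.
\end{proof}

We refer to the three terms of \eqref{eq:stitch} as the \emph{interior}, \emph{stitch} and \emph{exterior} terms.

\subsubsection{Estimating the magnetization near the stitch}

Let $b\geq1$ be an integer, and let $Z$ be a product of intervals, each with at least $4b+1$ sites. We average the outcomes on the scale $b$ with the probability distribution
$$
k(t)=\prod_{i=1}^d\frac{(2b+1-|t_i|)_+}{(2b+1)^2},\qquad t\in\Z^d .
$$
It is supported in $B_{2b}$ and bounded by $b^{-d}$. It changes by at most $b^{-d-1}$ along an edge.

Let $\varphi(x)$ be the point nearest to $x\in Z$, coordinate by coordinate, in the box $\{z:B_{2b}(z)\subset Z\}$. Then $|\varphi(x)-x|\leq2b$, and $\varphi$ maps an edge to an edge or to a single site. Define
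$$
w_x=\sum_zp_x(z)\,\xi_z,\qquad p_x(z)=k(z-\varphi(x)).
$$
This is a texture on $Z$. Its quality is governed by the mean misalignment on the scale $b$,
$$
G(x)=b^{-d}\sum_{t\in B_{5b}}g(x,x+t).
$$

\begin{lemma}\label{lem:average}
For an edge $xy$ with $x\in Z$, we have
\begin{align}
\E|w_x-w_y|^2&\leq C\big(b^{-2}G(x)+b^{-d-2}\big)&&\text{if }y\in Z,\label{eq:grad}\\
\E\,Q(w_x,m_y)&\leq C\big(G(y)+b^{-d}\big)&&\text{if }y\notin Z.\label{eq:match}
\end{align}
Moreover, for any finite set $Y$,
\begin{equation}\label{eq:sumG}
\sum_{x\in Y}G(x)\leq Cb^2E\big((Y)_{5b}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in Z$ and $q=p_x-p_y$. This function sums to zero, is supported in $B_{5b}(x)$, and satisfies $|q|\leq b^{-d-1}$. By \eqref{eq:twopoint},
$$
\E|w_x-w_y|^2=-\sum_{z,z'}q(z)q(z')g(z,z')+\kappa\sum_zq(z)^2 .
$$
The last term is at most $Cb^{-d-2}$. Lemma \ref{lem:chain} gives $g(z,z')\leq8g(z,x)+8g(x,z')$, so the first term is at most $Cb^{-2d-2}b^{2d}G(x)$. This proves \eqref{eq:grad}.

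Let $y\notin Z$. Using \eqref{eq:twopoint} again,
$$
\E\,Q(w_x,m_y)=2\sum_zp_x(z)g(z,y)-\sum_{z,z'}p_x(z)p_x(z')g(z,z')+\kappa\sum_zp_x(z)^2 .
$$
We drop the middle term, since $g\geq0$. As $p_x\leq b^{-d}$ and $p_x$ is supported in $B_{5b}(y)$, we get \eqref{eq:match}.

Finally, for each $t\in B_{5b}$ fix a shortest lattice path $\gamma_t$ from $0$ to $t$. It lies in $B_{5b}$ and has at most $5db$ edges. Apply Lemma \ref{lem:chain} along $x+\gamma_t$. A given edge belongs to at most $5db$ of these translates, so
$$
\sum_{x\in Y}g(x,x+t)\leq4(5db)^2E\big((Y)_{5b}\big).
$$
Summing over $t$ gives \eqref{eq:sumG}.
\end{proof}

\subsection{Two bounds on the energy increase due to stitching}

It remains to continue $w$ from the boundary of $Z$ into its interior. We do so in two ways. The first uses a thin layer and is efficient when the energy is large.

\begin{lemma}\label{lem:cube}
Let $R\geq2\rho$, and let $b\geq1$ satisfy $6b\leq R$ and $b^2\leq R$. If $\omega$ is a ground state in $B_{3R}$, then
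$$
E(B_R)\leq C_1\frac{b^2}{R}\,E(B_{4R})+C_1\frac{R^{d-1}}{b^2}.
$$
\end{lemma}

\begin{proof}
For each integer $N\in(2R,3R]$, apply Proposition \ref{prop:stitch} with $Z=B_N$ and
$$
v_x=\chi(x)w_x,\qquad\chi(x)=\Big(1-\frac{N-|x|}{b^2}\Big)_+ .
$$
The left side of \eqref{eq:stitch} is at least $E(B_R)$. We average the right side over the $R$ values of $N$. By \eqref{eq:sumG},
\begin{equation}\label{eq:Gcube}
\sum_{x\in B_{3R+1}}G(x)\leq Cb^2E(B_{4R}).
\end{equation}

\noindent\textbf{Interior term.} Only edges in the layer $Y_N=\{N-b^2\leq|x|\leq N\}$ contribute. For them, $|v_x-v_y|^2\leq2|w_x-w_y|^2+18b^{-4}$. By \eqref{eq:grad} and $d\geq2$, the term is at most
$$
C\sum_{x\in Y_N}\big(b^{-2}G(x)+b^{-4}\big).
$$
Each layer has at most $Cb^2R^{d-1}$ sites, and each site lies in at most $b^2+1$ layers. The average over $N$ is therefore at most
\begin{equation}\label{eq:both}
\frac CR\sum_{x\in B_{3R+1}}G(x)+C\frac{R^{d-1}}{b^2}.
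\end{equation}

\noindent\textbf{Stitch term.} We have $v_x=w_x$ for $|x|=N$. By \eqref{eq:match}, the term is at most $C\sum_{|y|=N+1}(G(y)+b^{-d})$. Its average is again bounded by \eqref{eq:both}.

\medskip
\noindent\textbf{Exterior term.} An edge lies in $B_{N+2\rho}\setminus B_N$ for at most $2\rho$ values of $N$. The average is at most $CE(B_{4R})/R$.

\medskip
Adding the three bounds and using \eqref{eq:Gcube} proves the lemma.
\end{proof}

The second continuation uses a thick annulus and is efficient when the energy is small. It bounds the energy in a tube by the energy around it.

\begin{lemma}\label{lem:tube}
Let $\ell\geq R\geq2\rho$ and $1\leq M\leq R/144$. If $\omega$ is a ground state in $T(5R,\ell)$, then
$$
E(T(R,\ell))\leq C_2M\big[E(T(6R,\ell+R))-E(T(R,\ell+R))\big]+C_2\frac{\ell^{d-2}}{M}+\Theta,
$$
where $\Theta=0$ for $d=2$ and $\Theta=C_2R^2\ell^{d-3}$ for $d\geq3$.
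\end{lemma}

\begin{proof}
Take $b=\lceil\sqrt{MR}\,\rceil$, so that $MR\leq b^2\leq4MR$ and $6b\leq R$. Let
$$
W=T(6R,\ell+R)\setminus T(R,\ell+R),\qquad Y=\{x:2R\leq|x^\perp|\leq5R+1,\ |x^\parallel|\leq\ell\}.
$$
Then $E(W)$ is at most the square bracket in the statement. Since $(Y)_{5b}\subset W$, \eqref{eq:sumG} gives
\begin{equation}\label{eq:Gtube}
\sum_{x\in Y}G(x)\leq Cb^2E(W).
\end{equation}

For an integer $N\in(4R,5R]$, let $Z=T(N,\ell)$. Consider the planar annulus $A=\{t\in\Z^2:2R\leq|t|\leq4R\}$, and define
$$
\bar w_x=\frac1{|A|}\sum_{t\in A}w_{(t,x^\parallel)},\qquad\chi(x)=\min\Big\{1,\Big(\frac{|x^\perp|-2R}{2R}\Big)_+\Big\},\qquad v_x=\chi(x)w_x+(1-\chi(x))\bar w_x .
$$
We apply Proposition \ref{prop:stitch} to this texture and average over $N$.

\medskip
\noindent\textbf{Interior term.} On an edge $xy\subset Z$, write
$$
v_x-v_y=\chi(x)(w_x-w_y)+(1-\chi(x))(\bar w_x-\bar w_y)+(\chi(x)-\chi(y))(w_y-\bar w_y).
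$$
We sum the square of each summand over the edges.
\begin{itemize}
\item The first summand vanishes unless $xy\subset Y$.
\item The second vanishes unless $x^\parallel\neq y^\parallel$. In that case Jensen's inequality bounds $|\bar w_x-\bar w_y|^2$ by the average of $|w_{(t,x^\parallel)}-w_{(t,y^\parallel)}|^2$ over $t\in A$. There are at most $C|A|$ values of $x^\perp$.
\item The third vanishes unless $x^\perp,y^\perp\in A$, and its square is at most $R^{-2}|w_y-\bar w_y|^2$. In each cross-section we use the Poincar\'e inequality
$$
\sum_{t\in A}|f_t-\bar f|^2\leq CR^2\sum_{\text{edges }tt'\subset A}|f_t-f_{t'}|^2,
$$
where $\bar f$ is the mean of $f$ on $A$. It holds because $A$ is a ring of four rectangles with sides of order $R$, consecutive ones overlapping in a square of side of order $R$.
\end{itemize}
Altogether,
$$
\sum_{xy\subset Z}\E|v_x-v_y|^2\leq C\sum_{xy\subset Z\cap Y}\E|w_x-w_y|^2\leq CE(W)+C\ell^{d-2}\frac{R^2}{b^4}.
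$$
The second inequality uses \eqref{eq:grad}, \eqref{eq:Gtube} and $d\geq2$.

\medskip
\noindent\textbf{Stitch term.} For an edge leaving $Z$ through its side, we have $v_x=w_x$ and $|y^\perp|=N+1$. By \eqref{eq:match} and \eqref{eq:Gtube}, these edges contribute on average at most
$$
\frac CR\sum_{y\in Y}G(y)+CR\,\ell^{d-2}b^{-d}\leq C\frac{b^2}{R}E(W)+C\ell^{d-2}\frac{R}{b^2}.
$$
For $d\geq3$, there are also at most $CR^2\ell^{d-3}$ edges leaving through the ends of the tube. For these we use $Q\leq16$.

\medskip
\noindent\textbf{Exterior term.} An edge of $(Z)_{2\rho}\setminus Z$ either lies in $W$ or has an endpoint with $\ell<|x^\parallel|\leq\ell+2\rho$. The second kind occurs only for $d\geq3$, and there are at most $CR^2\ell^{d-3}$ such edges.

\medskip
The lemma follows from $b^2/R\leq4M$ and $R^2/b^4\leq R/b^2\leq1/M$.
\end{proof}

\subsection{Isoperimetry}

We first iterate Lemma \ref{lem:cube}. This improves the trivial bound $E(B_R)\leq CR^d$ by two powers of $R$.

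\begin{lemma}\label{lem:growth}
If $\omega$ is a ground state in $B_L$, then $E(B_R)\leq C_3R^{d-2}$ for $1\leq R\leq L^{1/3}$.
\end{lemma}

\begin{proof}
We may assume $C_1\geq1$. Put $\theta=4^{-d-1}/C_1$ and $b=\lfloor\sqrt{\theta R}\rfloor$. There is a constant $R_*$ such that, for $R\geq R_*$, this $b$ is admissible in Lemma \ref{lem:cube} and satisfies $b^2\geq\theta R/4$. Hence
$$
E(B_R)\leq4^{-d-1}E(B_{4R})+CR^{d-2}\qquad\text{for }R_*\leq R\leq L/4 .
$$
Let $j$ be the largest integer with $4^jR\leq L$. Iterating $j$ times and then using the trivial bound, we find
$$
E(B_R)\leq C4^{-(d+1)j}(4^jR)^d+CR^{d-2}\sum_{i\geq0}4^{-3i}\leq C\frac{R^{d+1}}{L}+CR^{d-2}.
$$
This is at most $CR^{d-2}$, because $R^3\leq L$. For $R<R_*$ the claim is trivial.
\end{proof}

For $d=2$, the energy in a square is thus bounded independently of its size. Most annuli must then contain little energy, and Lemma \ref{lem:tube} transfers this smallness to the region they enclose.

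\begin{proof}[Proof of Theorem \ref{thm:plane}]
We may assume that $L$ exceeds a large constant and that $C_2\geq C_3$. Let $R_j=6^j\lceil L^{1/6}\rceil$, and let $j_*$ be the largest integer with $R_{j_*}\leq L^{1/3}$. Then $j_*\geq c\log L$. The numbers $e_j=E(B_{R_j})$ are non-decreasing, and $e_j\leq C_3$ for $j\leq j_*$ by Lemma \ref{lem:growth}. We must bound $e_0$, and we may assume $e_0\geq1/\log L$.

For $j<j_*$, the number $M=2C_2/e_j$ lies between $1$ and $2C_2\log L\leq R_j/144$. With this choice, Lemma \ref{lem:tube} reads
$$
e_j\leq\frac{2C_2^2}{e_j}(e_{j+1}-e_j)+\frac{e_j}{2}.
$$
Hence $e_{j+1}\geq e_j+e_j^2/(4C_2^2)$, and so
$$
\frac1{e_j}-\frac1{e_{j+1}}\geq\frac{1}{4C_2^2+e_j}\geq\frac{1}{4C_2^2+C_3}.
$$
Summing over $j<j_*$ gives $1/e_0\geq c\log L$, which is the first claim.

A ground state on $\Z^2$ is a ground state in every $B_L$. Letting $L\to\infty$, we see that $g$ vanishes on all edges, so the state is aligned by Lemma \ref{lem:aligned}. The converse was noted after Assumption \ref{ass}.
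\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
Item 1 is Lemma \ref{lem:growth}, whose constant does not depend on the choice of origin.

For item 2, note that $T(R,\ell)\subset B_\ell$ for $\ell\geq R$. By item 1, $\ell^{2-d}E(T(R,\ell))\leq C_3$. Any sequence $\ell\to\infty$ therefore has a subsequence along which
$$
\mathcal E(R)=\lim\ell^{2-d}E(T(R,\ell))
$$
exists for all $R$. The function $\mathcal E$ is non-decreasing and bounded by $C_3$. Replacing $\ell$ by $\ell+R$ adds only $O(\ell^{d-3})$ edges to a tube of fixed width. Lemma \ref{lem:tube} thus gives
$$
\mathcal E(R)\leq C_2M\big(\mathcal E(6R)-\mathcal E(R)\big)+C_2/M
$$
for all $R\geq\max\{2\rho,144M\}$. Letting first $R\to\infty$ and then $M\to\infty$, we conclude that $\mathcal E=0$. Since the initial sequence was arbitrary, item 2 follows.

For item 3, suppose first that $\omega$ is periodic in the last $d-2$ coordinate directions. If $g(x,y)>0$ on some edge, then a tube $T(R,\ell)$ with $R$ fixed and large contains a number of order $\ell^{d-2}$ of translates of that edge by periods. This contradicts item 2. So $g$ vanishes on all edges, and $\omega$ is aligned.

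For a general group of rank $d-2$, choose a basis $f_1,\dots,f_d$ of $\Z^d$ such that non-zero multiples of $f_3,\dots,f_d$ belong to the group. Choose $r$ so that $B_r$ contains all the $f_i$, and put $h'_x=|B_r|^{-1}\sum_{y\in B_r(x)}h_y$. These terms define the same commutators $[H,A]$ as the $h_x$. Now use the $f_i$ as coordinate directions. The endpoints of a new edge are joined by a path of old edges of bounded length, and conversely. By Lemma \ref{lem:chain}, the $h'_x$ satisfy Assumption \ref{ass} in the new coordinates, with different constants. The previous case applies.
\end{proof}

\appendix

\section{Appendix: Reduction to qubits}\label{app:qubits}

Identify the space of a spin $S$ with the symmetric subspace of $2S$ qubits. A state $\omega$ then becomes a state of the qubits, whose GNS vector we call $\psi$. The Pauli vector $\sigma_x$ of the first qubit at $x$, compressed to the symmetric subspace, equals $s_x$. For $x\neq y$, the swap $\tau_{xy}$ of the first qubits at $x$ and $y$ satisfies $\sigma_x\cdot\sigma_y=2\tau_{xy}-1$. Hence
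$$
g(x,y)=2\langle\psi,(1-\tau_{xy})\psi\rangle=\|(1-\tau_{xy})\psi\|^2 .
$$

\begin{proof}[Proof of Lemma \ref{lem:chain}]
After erasing loops, we may assume that the sites are distinct and $k\geq1$. Then $\tau_{x_0x_k}$ is a product of $2k-1$ swaps $\tau_{x_{i-1}x_i}$, each occurring at most twice. For unitaries $U_i$, we have $\|(1-U_1\cdots U_j)\psi\|\leq\sum_i\|(1-U_i)\psi\|$. Therefore
$$
g(x_0,x_k)^{1/2}\leq2\sum_{i=1}^kg(x_{i-1},x_i)^{1/2}.
$$
Square this and apply the Cauchy--Schwarz inequality. The result holds in every state, so it is an operator inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:aligned}]
Aligned states have $g=0$ by \eqref{eq:coherent}. Conversely, suppose that $g$ vanishes on all edges. Then $\psi$ is fixed by the swaps along edges and by the swaps within each site. These generate all finite permutations of the qubits.

By St\o rmer's theorem \cite{Stormer}, a permutation invariant state of infinitely many qubits has the form $\int\varrho^{\otimes\infty}\,\nu(d\varrho)$, with $\nu$ a probability measure on one-qubit density matrices. The expectation of a swap is $\int\operatorname{tr}\varrho^2\,\nu(d\varrho)$, and here it equals one. So $\nu$ is concentrated on pure states. Finally, $2S$ copies of a pure qubit state form a coherent state $\ket u$.
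\end{proof}

\section{Appendix: Projection onto the sphere}\label{app:projection}

\begin{proof}[Proof of Lemma \ref{lem:projection}]
We have $\pi_a(v)=F_a\big(\frac{v-a}{|v-a|}\big)$, where for $e\in\Sph$
$$
F_a(e)=a+\Big(\sqrt{(a\cdot e)^2+1-|a|^2}-a\cdot e\Big)e .
$$
The expression under the root is at least $3/4$, so $F_a$ is Lipschitz, uniformly in $|a|\leq1/2$. Combining this with $\big|\frac p{|p|}-\frac{p'}{|p'|}\big|\leq\frac{2|p-p'|}{|p|}$, we get
$$
|\pi_a(v)-\pi_a(v')|\leq C\,\frac{|v-v'|}{|v-a|}.
$$
The function $|v-a|^{-2}$ is locally integrable in $\R^3$, and $\E_a|v-a|^{-2}\leq C$ uniformly in $v$. This proves the first inequality.

For the second, write $m$ as a convex combination of unit vectors. Both sides are affine in $m$, so we may assume $|m|=1$. Then $\pi_a(m)=m$ and
$$
1-\pi_a(v)\cdot m=\tfrac12|\pi_a(v)-\pi_a(m)|^2,\qquad Q(v,m)=|v-m|^2 .
$$
The second inequality now follows from the first.
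\end{proof}

\end{document}
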